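\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\tA}{\tilde A}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}

\begin{document}

\title[Symplectic geography up to the BMY line]{Minimal symplectic 4-manifolds with all Chern numbers allowed by the Bogomolov--Miyaoka--Yau inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every pair of integers $(e,\sigma)$ with $2e+3\sigma\ge0$, $e\ge 3\sigma$ and $e+\sigma\equiv0\pmod 4$, without exception, consists of the Euler characteristic and signature of a minimal symplectic 4-manifold. Whenever $e>3\sigma$ the manifold can be taken to have free fundamental group. The examples are obtained from elliptic surfaces by a symplectic surgery which replaces several fishtail fibers with the complement of a collection of tori of square $-1$.
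\end{abstract}

\maketitle

\section{Introduction}

In \cite{Hir}, Hirzebruch describes four elliptic curves in an abelian surface which pass through one point and are otherwise disjoint. After one blow up they become disjoint tori of square $-1$. We show that the complement of these tori can be glued symplectically into an elliptic surface in place of four fishtail fibers, and we use this operation to fill the symplectic geography plane all the way up to the Bogomolov--Miyaoka--Yau (BMY) line.

Write $e$ for the Euler characteristic and $\sigma$ for the signature. A closed symplectic 4-manifold has $e+\sigma\equiv 0\pmod 4$. If it is minimal and neither rational nor ruled, then $2e+3\sigma\ge 0$ by theorems of Taubes and Liu \cite{T2,Liu}. It is conjectured that such a manifold also satisfies the BMY inequality $e\ge3\sigma$ (see \cite[Problem 4.90]{K3}). Our main result says that there are no other restrictions.

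\medskip
\noindent{\bf Theorem A.} {\em Suppose that the integers $e$ and $\sigma$ satisfy
$$e+\sigma\equiv 0\pmod 4,\qquad 2e+3\sigma\ge 0,\qquad e\ge 3\sigma.$$
Then there is a closed minimal symplectic $4$-manifold, neither rational nor ruled, with Euler characteristic $e$ and signature $\sigma$. If $e>3\sigma$, it can be chosen to have free fundamental group.}
\medskip

Put $c_1^2=2e+3\sigma$ and $\chi_h=\frac14(e+\sigma)$. Theorem A realizes every lattice point of the cone $0\le c_1^2\le 9\chi_h$, and it realizes every point with $c_1^2\le 9\chi_h-1$ with a free fundamental group. Thus the BMY conjecture is equivalent to the statement that this cone is exactly the set of Chern numbers of minimal symplectic 4-manifolds which are neither rational nor ruled. Since free groups are residually finite, the examples below the line are irreducible \cite{HK}. Those with $2\le c_1^2\le 9\chi_h-2$ can be chosen to have infinitely many minimal symplectic smooth structures (Proposition \ref{botany}).

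\medskip

For non-positive signature much more is known. Akhmedov, Baldridge, Baykur, Kirk and Park \cite{ABBKP} realized all but four of the points with $0\le c_1^2\le 8\chi_h-2$ by simply connected manifolds. Akhmedov and Park \cite{AP} completed the range of negative signature, and the work of Baykur and Hamada \cite{BH} and Baykur \cite{Bay} covers signature zero for $\chi_h\ge2$.

Positive signature has proved harder. Stipsicz \cite{St}, Niepel \cite{Ni}, and Baldridge and Kirk \cite{BK} found families with $c_1^2/\chi_h\to9$, and Roulleau and Urz\'ua \cite{RU} did so among simply connected complex surfaces. See \cite{ASY} for small examples and \cite{FHP} for the spin case. The BMY line itself is filled by ball quotients, namely the finite covers of the Cartwright--Steger surface \cite{CS}; explicit Lefschetz fibrations on the line are given in \cite{BSS}. We know of no construction in the literature, with any fundamental group, which fills the lines $c_1^2=9\chi_h-1,\ 9\chi_h-2,\dots$ next to it.

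\medskip

The difficulty is the following. A symplectic sum \cite{Go} along a surface of genus $g$ increases $e-3\sigma$ by $4(g-1)$, so only sums along tori come at no cost, and a compact ball quotient has no symplectic tori. We use instead a non-compact ball quotient, the complement of Hirzebruch's four tori, and glue along its cusps. This also comes at no cost.

The idea of joining complex hyperbolic pieces to torus bundles along nilmanifolds appears, in the smooth setting, in Hillman's discussion of geometric decompositions \cite[Chapter 7]{Hil}. The same pair of descriptions of a nilmanifold underlies the hyperk\"ahler rotation between complements of elliptic curves in del Pezzo surfaces and complements of singular elliptic fibers \cite{CJL}. What we need is a symplectic form on the union, together with control of minimality and of the fundamental group.

\medskip

As in \cite{ABBKP}, the construction can be attached to a given manifold which contains a suitable torus. The cone of slope 8 obtained there is replaced by the closed cone of slope 9, at the price of a free factor in the fundamental group. We denote the free group of rank $c$ by $F_c$.

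\medskip
\noindent{\bf Theorem B.} {\em Let $Y$ be a closed minimal symplectic $4$-manifold containing a symplectic torus $T$ of square zero, and suppose that every loop on $\partial(nbd(T))$ is nullhomotopic in $Y-T$. Then for all integers $c,\chi$ with $2\le c\le 9\chi$ there is a closed minimal symplectic $4$-manifold $Y'$ with
$$c_1^2(Y')=c_1^2(Y)+c,\qquad \chi_h(Y')=\chi_h(Y)+\chi,\qquad \pi_1(Y')\cong\pi_1(Y)*F_c.$$}

We do not prove the BMY inequality, and our new manifolds are not simply connected. Theorem A settles the existence half of the geography problem when the fundamental group is unrestricted, and, off the BMY line, when it is required to be free. It does not settle the simply connected version.

\medskip

Here is an outline of the argument. We begin with the elliptic surface $E(\chi)$, which has $c_1^2=0$ and $12\chi$ fishtail fibers. We use two models, $M_3$ and $M_4$, which contain three and four disjoint symplectic tori of square $-1$ respectively. Replacing $j$ fishtail fibers by the complement of the tori in $M_j$ preserves $\chi_h$ and increases $c_1^2$ by $j-1$. There are just enough fishtail fibers to reach $c_1^2=9\chi$.

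The gluing identifies the regular fiber with a rim torus of each torus of square $-1$. The result is symplectic provided these rim tori can all be given the same positive area, and this is a linear condition in $H_1(M_j;\RR)$. If even one fishtail fiber is left over, it kills the fundamental group of the regular fiber. This in turn kills the fundamental group of every piece, and only the fundamental group of the gluing graph survives. Minimality follows from a description of the canonical class.

\section{Tori of square $-1$ and fishtail fibers}\label{local}

Let $N$ be the quotient of $\RR^3$, with coordinates $(x,y,\theta)$, by the group generated by the three maps sending $(x,y,\theta)$ to
$$(x,y,\theta+1),\qquad (x,y+1,\theta),\qquad (x+1,y,\theta-y).$$
The forms $dx$, $dy$ and
$$\alpha=d\theta+x\,dy,\qquad \eta_0=\alpha\wedge dy=d\theta\wedge dy$$
descend to $N$. They satisfy $d\alpha=dx\wedge dy$ and $d\eta_0=0$.

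The projection to $(x,y)$ makes $N$ a circle bundle over a torus, and the projection to $x$ makes it a torus bundle over a circle. The $\theta$-circle is a commutator in $\pi_1(N)$, so $b_1(N)=2$, and the tori
$$F=\{x=0\},\qquad R=\{y=0\}$$
form a basis of $H_2(N;\RR)$. We orient $F$ by $d\theta\wedge dy$. Then
\begin{equation}\label{periods}
\int_F\eta_0=1,\qquad \int_R\eta_0=0.
\end{equation}
In particular $[\eta_0]$ is Poincar\'e dual, up to sign, to the circle $\{y=\theta=0\}$.

The manifold $N$ arises in two ways.

\medskip

First, let $T$ be a symplectic torus of square $-1$ and area $a$ in a symplectic 4-manifold $(M,\omega)$. By a {\em marking} of $T$ we mean a basis $(\delta,\gamma)$ of $H_1(T;\ZZ)$ with $\delta\cdot\gamma=1$. A marking gives an identification of $T$ with $(\RR^2/\ZZ^2,\,a\,dx\wedge dy)$ under which $\delta$ is the $x$-circle and $\gamma$ is the $y$-circle.

Collapsing the $\theta$-circles over $\rho=a$ in $([a,a+4\epsilon)\times N,\,d(\rho\alpha))$ produces a symplectic disk bundle of Euler number $-1$ over this torus. By the symplectic neighborhood theorem \cite{MS1}, for small $\epsilon$ there is therefore a tubular neighborhood of $T$ with
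\begin{equation}\label{model}
\big(nbd(T)-T,\ \omega\big)\cong\big((a,a+4\epsilon)\times N,\ d(\rho\alpha)\big).
\end{equation}
The $\theta$-circle is the meridian of $T$, and $F$ is the rim torus over $\gamma$.

\begin{lem}\label{Zside}
Let $(M,\omega)$ be a closed, possibly disconnected, symplectic $4$-manifold. Let $T_1,\dots,T_k\subset M$ be disjoint symplectic tori of square $-1$, with areas $a_i$ and markings $(\delta_i,\gamma_i)$ such that
$$\delta_1+\dots+\delta_k=0\quad\text{in } H_1(M;\RR).$$
Choose disjoint neighborhoods as in \eqref{model}, and let $Z\subset M$ be the complement of the smaller neighborhoods $\{\rho<a_i+\epsilon\}$ of the $T_i$.

There is a closed $2$-form $\eta$ on $Z$ with the following property. For every $\lambda>0$ and every sufficiently small $t>0$ there is a symplectic form $\omega_Z$ on $Z$ such that
\begin{enumerate}
\item $\omega_Z=t(\eta_0+\lambda\, dx\wedge d\rho)$ near $\partial Z$,
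\item $\omega_Z=\omega+t\eta$ outside the collars $\{a_i+\epsilon\le\rho\le a_i+3\epsilon\}$,
\item $\omega_Z$ is joined to $\omega|_Z$ by a path of symplectic forms.
\end{enumerate}
\end{lem}

\begin{proof}
The kernel of $H_1(Z;\RR)\to H_1(M;\RR)$ is spanned by the meridians of the $T_i$, and these are nullhomologous in $\partial Z$. Hence the map is injective, and the sum of the $k$ circles $\{y=\theta=0\}\subset\partial Z$ vanishes in $H_1(Z;\RR)$. By Poincar\'e duality, the class in $H^2(\partial Z;\RR)$ which equals $[\eta_0]$ on every component extends over $Z$. Choose a closed 2-form $\eta$ on $Z$ which equals $\eta_0$ on a neighborhood of each collar. Take $t$ so small that $\omega+t'\eta$ is symplectic on $Z$ for $0\le t'\le t$.

Consider one collar and write $a=a_i$. Choose smooth non-decreasing functions $u(\rho)$ and $v(\rho)$ on $[a+\epsilon,a+3\epsilon]$ so that
\begin{itemize}
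\item $u=0$ near $a+\epsilon$, and $u=\rho$ for $\rho\ge a+2\epsilon$;
\item $v'=t\lambda$ near $a+\epsilon$, $v'>0$ for $\rho\le a+2\epsilon$, and $v'=0$ near $a+3\epsilon$.
\end{itemize}
On the collar define the closed form
\begin{align*}
\omega_Z&=d(u\,\alpha-v\,dx)+t\eta_0\\
&=d\rho\wedge(u'\alpha-v'dx)+(u\,dx+t\alpha)\wedge dy.
\end{align*}
It equals $t(\eta_0+\lambda\,dx\wedge d\rho)$ near $\rho=a+\epsilon$. It equals $\omega+t\eta$ near $\rho=a+3\epsilon$, and we extend it by $\omega+t\eta$ outside the collars. Its square on the collar is
\begin{equation}\label{square}
\omega_Z^2=2\,(uu'+tv')\;d\rho\wedge\alpha\wedge dx\wedge dy .
\end{equation}
Both $uu'$ and $tv'$ are non-negative. The first is positive for $\rho\ge a+2\epsilon$, and the second is positive for $\rho\le a+2\epsilon$. Thus $\omega_Z$ is symplectic.

For the last assertion, replace $(u,v,t)$ by
$$\big((1-r)u+r\rho,\ (1-r)v,\ (1-r)t\big),\qquad 0\le r\le1.$$
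For $r>0$ the first function and its derivative are positive, so \eqref{square} shows that these forms are symplectic. For $r=1$ we recover $\omega$.
\end{proof}

\medskip

Second, let $\pi:E(n)\to\CP^1$, $n\ge1$, be a simply connected K\"ahler elliptic surface with a section, whose singular fibers are $12n$ fishtails, that is, nodal spheres. It has $e=12n$ and $\sigma=-8n$. Its canonical class is $n-2$ times the fiber, and its monodromy factorization is $(t_at_b)^{6n}$, where $a,b$ are curves meeting once. In particular the monodromy group is $SL_2(\ZZ)$ (see \cite[Chapters 3 and 8]{GS}).

Near a critical value there is a coordinate $q$ on the base for which the fiber over $q\neq0$ is $\CC^*/q^{\ZZ}$, and $\CC^*$ also parameterizes the smooth part of the fiber over $q=0$ (\cite[Chapter V]{BHPV}). Let $\xi$ be the coordinate on $\CC^*$. For large $s$, the formulae
\begin{equation}\label{tate}
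\tau=x+is,\qquad q=e^{2\pi i\tau},\qquad \xi=e^{2\pi i(\theta+\tau y)}
\end{equation}
identify $\{s\}\times N$ with the preimage of the circle $|q|=e^{-2\pi s}$. The torus $F$ is a regular fiber with its complex orientation, the base is oriented by $dx\wedge ds$, and $s$ increases towards the fishtail fiber.

\begin{lem}\label{Pside}
Choose $k$ fishtail fibers of $E(n)$, where $1\le k\le 12n$. Let $P$ be the complement of their neighborhoods $\{|q|<e^{-2\pi s_0}\}$, with $s_0$ large. For large $\lambda$ there is a symplectic form $\omega_P$ on $P$ such that
\begin{enumerate}
\item $\omega_P=\eta_0+\lambda\,dx\wedge ds$ near $\partial P$,
\item the regular fibers are symplectic,
\item the canonical class of $\omega_P$ vanishes in $H^2(P;\RR)$.
\end{enumerate}
\end{lem}

\begin{proof}
We use Thurston's argument \cite{Th}. Let $\omega_E$ be a K\"ahler form on $E(n)$ for which the fiber has area $1$. The torus $R$ bounds the solid torus $\{|\xi|=1,\ |q|\le e^{-2\pi s_0}\}$, so $\int_R\omega_E=0$. By \eqref{periods}, on each collar $[s_0-1,s_0]\times N$ we can write $\omega_E=\eta_0+d\nu$.

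Let $\phi(s)$ be a function with values in $[0,1]$ which equals $1$ near $s_0-1$ and $0$ near $s_0$. Define a closed form $\beta$ on $P$ to be $\eta_0+d(\phi\nu)$ on the collars and $\omega_E$ elsewhere. Its restriction to a fiber in a collar is $(1-\phi)\eta_0+\phi\,\omega_E$, which is positive.

Let $\omega_B$ be an area form on $\pi(P)$ which equals $dx\wedge ds$ near the boundary, and set
$$\omega_P=\beta+\lambda\,\pi^*\omega_B.$$
Outside the collars this form is K\"ahler. On the collars, $\omega_P^2=\beta^2+2\lambda\,\beta\wedge\pi^*\omega_B$ is positive for large $\lambda$. This proves the first two assertions.

For large $\lambda$ the same estimate holds along the straight line from $\beta$ to $\omega_E$. Hence $\omega_P$ deforms to a K\"ahler form, and its canonical class is the restriction of that of $E(n)$. This restriction is zero, because the fiber class has a representative disjoint from $P$.
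\end{proof}

\section{Blocks and fishtail replacement}

The following definition collects the properties of our models. The first gives a symplectic form, the second controls the fundamental group, and the third gives minimality. We write $K_M$ for the canonical class, and on closed 4-manifolds we identify $H^2$ with $H_2$.

\begin{df}\label{block}
A {\em block} is a closed connected symplectic 4-manifold $M$ together with disjoint symplectic tori $T_1,\dots,T_j$ of square $-1$, $j\ge1$, with markings $(\delta_i,\gamma_i)$, such that:
\begin{enumerate}
\item $\delta_1+\dots+\delta_j=0$ in $H_1(M;\RR)$.
\item The curves $\gamma_1,\dots,\gamma_j$ normally generate $\pi_1(M)$.
\item In $H_2(M;\RR)$ one can write
$$K_M+[T_1]+\dots+[T_j]=[C]+\Theta.$$
Here $C$ is a closed holomorphic curve for some tame almost complex structure, possibly singular, reducible or non-reduced, which misses the $T_i$ and has no component of geometric genus zero. The class $\Theta$ is a real linear combination of smoothly embedded tori of square zero which miss the $T_i$.
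\end{enumerate}
\end{df}

Suppose that we are given $m$ blocks containing $k$ tori in all, and that $k\le 12n$. Let $M$ be their disjoint union. Form $Z\subset M$ as in Lemma \ref{Zside}, taking the neighborhoods \eqref{model} small enough to miss the curves $C$ and the tori appearing in the classes $\Theta$. Form $P\subset E(n)$ as in Lemma \ref{Pside}. The identifications \eqref{model} and \eqref{tate} exhibit both $\partial Z$ and $\partial P$ as $k$ copies of $N$. Pair off the components and glue by the identity of $N$. We call the closed connected 4-manifold
$$X=P\cup Z$$
a {\em fishtail replacement} of $E(n)$ by the given blocks.

\begin{thm}\label{glue}
The manifold $X$ has a symplectic form for which the regular fibers in $P$ are symplectic, and
$$e(X)=12n+e(M)-k,\qquad \sigma(X)=-8n+\sigma(M)+k.$$
\end{thm}

\begin{proof}
Fix $\lambda$ as in Lemma \ref{Pside}. By the first condition in Definition \ref{block}, Lemma \ref{Zside} applies with this $\lambda$ and any small $t$. Join the collars at the $i$th boundary component by setting $s-s_0=\rho-a_i-\epsilon$. Then $P$ is the side $s\le s_0$ and $Z$ is the side $s\ge s_0$. Near the common boundary, both $t\omega_P$ and $\omega_Z$ equal $t(\eta_0+\lambda\,dx\wedge ds)$. They therefore define a symplectic form $\omega_X$ on $X$, which induces the given orientations of $P$ and $Z$.

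A fishtail neighborhood has $e=1$ and $\sigma=0$, and a neighborhood of $T_i$ has $e=0$ and $\sigma=-1$. The formulae follow from additivity of the Euler characteristic and the signature.
\end{proof}

Let $\mathcal G$ be the graph with one vertex for $P$, one vertex for each component of $Z$, and one edge for each component of $\partial P$. It is connected, with $m+1$ vertices and $k$ edges, so $\pi_1(\mathcal G)\cong F_{k-m}$.

\begin{prop}\label{pi1}
If $k<12n$, then $\pi_1(X)\cong F_{k-m}$.
\end{prop}

\begin{proof}
By the Seifert--Van Kampen theorem, killing in $\pi_1(X)$ all loops which lie in $P$ or in a component of $Z$ leaves $\pi_1(\mathcal G)$. It therefore suffices to show that all such loops are already nullhomotopic in $X$. This is a statement about free homotopy classes, so we need not keep track of base points.

Since $k<12n$, the piece $P$ contains a fishtail fiber, and its vanishing cycle is nullhomotopic in $P$. Every loop in the set of regular values of $\pi$ can be pushed into $\pi(P)$, so the images of this vanishing cycle under the monodromy group are also nullhomotopic in $P$. The monodromy group is $SL_2(\ZZ)$. Hence every loop in a regular fiber is nullhomotopic in $P$.

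Let $Z_0$ be a component of $Z$, lying in the block $M_0$. For each torus $T_i\subset M_0$, the meridian of $T_i$ and a push off of $\gamma_i$ lie on the regular fiber $F\subset\partial P$. Thus $\pi_1(Z_0)\to\pi_1(X)$ kills the meridians, so it factors through $\pi_1(M_0)$. It also kills the $\gamma_i$. By the second condition in Definition \ref{block}, it is trivial.

Finally, $\pi_1(P)$ is generated by the fundamental groups of a regular fiber and of the part of the section lying in $P$. The latter is a planar surface, so its fundamental group is normally generated by its boundary curves. These lie in $\partial P=\partial Z$ and so are nullhomotopic in $X$. Hence $\pi_1(P)\to\pi_1(X)$ is trivial.
\end{proof}

\section{Minimality}

A fishtail replacement is not a symplectic sum, so Usher's minimality criterion \cite{Us} does not apply to it. We argue directly, using the following standard facts about a closed symplectic 4-manifold $X$ with $b^+>1$.

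\begin{enumerate}
\item[(a)] The canonical class $K_X$ is a Seiberg--Witten basic class \cite{T1}. If $\cE$ is the class of a symplectic sphere of square $-1$, then $K_X\cdot\cE=-1$ and $K_X-2\cE$ is also a basic class, by the blow up formula \cite[Section 2.4]{GS}.
\item[(b)] Every basic class has zero pairing with every smoothly embedded torus of square zero, by the adjunction inequality \cite{KM}.
\item[(c)] For every tame almost complex structure $J$, a class $\cE$ as in (a) is a sum of classes of $J$-holomorphic spheres. Distinct irreducible $J$-holomorphic curves have non-negative intersection number \cite{MS2}.
\end{enumerate}

\begin{thm}\label{minimal}
Let $X$ be a fishtail replacement with $b^+(X)>1$, equipped with the form $\omega_X$ of Theorem \ref{glue} for a sufficiently small $t$. Then $X$ is minimal.
\end{thm}

\begin{proof}
We use real coefficients. Let $C$ and $\Theta$ now denote the sums, over all the blocks, of the curves and classes in Definition \ref{block}. They are supported in the interior of $Z$, so we may regard them as lying in $X$.

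Consider the class $K_X-[C]-\Theta\in H^2(X)$. Its restriction to $P$ vanishes by Lemma \ref{Pside}. By the third assertion of Lemma \ref{Zside}, its restriction to $Z$ is that of
$$K_M-[C]-\Theta=-\textstyle\sum_i[T_i],$$
which vanishes because the $T_i$ miss $Z$. The Mayer--Vietoris sequence shows that the class comes from $H^1(\partial P)$. In other words, it is represented by a 2-cycle in $\partial P$. Now $H_2(\partial P)$ is spanned by copies of $F$ and $R$, and these are tori of square zero in $X$. Thus
\begin{equation}\label{canonical}
K_X=[C]+\Theta',
\end{equation}
where $\Theta'$ is a linear combination of embedded tori of square zero.

Suppose that $\cE$ is the class of a symplectic sphere of square $-1$ in $X$. By (a) and (b), both $K_X$ and $K_X-2\cE$ are orthogonal to $\Theta'$, so $\cE\cdot\Theta'=0$. Then \eqref{canonical} gives
$$\cE\cdot[C]=\cE\cdot K_X=-1.$$

Near $C$ the form $\omega_X$ equals $\omega+t\eta$. For small $t$ it therefore tames the almost complex structure of Definition \ref{block} on a neighborhood of $C$, and there is an $\omega_X$-tame $J$ on $X$ for which $C$ is holomorphic. By (c), $\cE$ is a sum of $J$-holomorphic spheres. None of these has image a component of $C$, because $C$ has no component of genus zero. Hence $\cE\cdot[C]\ge0$, a contradiction.
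\end{proof}

\section{The model blocks}

Let $\zeta=e^{\pi i/3}$, so that $\zeta^2=\zeta-1$, and let $\Gamma=\ZZ[\zeta]$. We identify $H_1(\CC/\Gamma)$ with $\Gamma$. The intersection pairing, which we write $\langle\ ,\ \rangle$ in this section to distinguish it from multiplication, is determined by $\langle1,\zeta\rangle=1$.

Let $A=\CC/\Gamma\times\CC/\Gamma$, with coordinates $(z,w)$, so that $\pi_1(A)=H_1(A)=\Gamma^2$. Hirzebruch's four elliptic curves \cite{Hir} are the images of the embeddings $\CC/\Gamma\to A$ given by
$$\iota_1(p)=(p,0),\quad \iota_2(p)=(0,p),\quad \iota_3(p)=(p,p),\quad \iota_4(p)=(p,\zeta p).$$
Since $\zeta$ and $\zeta-1$ are units of $\Gamma$, any two of these maps give an isomorphism $\CC/\Gamma\times\CC/\Gamma\to A$. In particular any two of the curves meet only at the origin, transversally.

Let $\tA$ be the blow up of $A$ at the origin. Give it a K\"ahler form which agrees with the flat product form outside a small ball. The exceptional curve $S$ is a canonical divisor. The proper transforms $T_1,\dots,T_4$ of the four curves are disjoint holomorphic tori of square $-1$, and each meets $S$ once. We have $e(\tA)=1$ and $\sigma(\tA)=-1$.

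\begin{lem}\label{curve}
Let $j=3$ or $4$, let $D=T_1+\dots+T_j$, and let $U$ be a neighborhood of $S\cup D$ in $\tA$. There is an effective divisor $C\subset U$ which misses $D$, has no rational component, and is homologous in $U$ to $S+D$.
\end{lem}

\begin{proof}
Write $K$ for the canonical bundle of $\tA$. By adjunction, $K(D)$ restricts on $T_i$ to the trivial bundle $K_{T_i}$. There is an exact sequence
$$H^0(\tA,K(D))\longrightarrow\bigoplus_{i=1}^jH^0(T_i,K_{T_i})\stackrel{\partial}{\longrightarrow}H^1(\tA,K)\cong\CC^2,$$
in which $\partial$ is Serre dual to the restriction map $H^1(\tA,\cO)\to\bigoplus_iH^1(T_i,\cO)$. Restriction to any two of the $T_i$ is an isomorphism, because $A$ is their product. Hence $\partial$ takes generators of the $j$ summands to pairwise independent vectors in $\CC^2$. Since $j\ge3$, these vectors satisfy a linear relation in which every coefficient is non-zero. It follows that $K(D)$ has a section $f_1$ which vanishes nowhere on $D$.

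Let $f_0$ be a section of $K(D)$ with divisor $S+D$, and let $C_\kappa$ be the divisor of $f_0+\kappa f_1$. For small $|\kappa|$ these divisors lie in $U$ and are homologous there to $C_0=S+D$. For $\kappa\ne0$ they miss $D$. An abelian surface contains no rational curves, so the only rational curve in $\tA$ is $S$, and $S$ meets $D$. Thus $C=C_\kappa$ has the required properties for small $\kappa\neq0$.
\end{proof}

\begin{thm}\label{M4}
There is a block $M_4$ with four tori, $e(M_4)=1$ and $\sigma(M_4)=-1$.
\end{thm}

\begin{proof}
Take $M_4=\tA$. Use $\iota_i$ to identify $H_1(T_i)$ with $\Gamma$, and choose the following markings.
$$\begin{array}{c|cc|cc}
i&\delta_i&\gamma_i&\iota_i(\delta_i)&\iota_i(\gamma_i)\\ \hline
1&-1-\zeta&1&(-1-\zeta,\ 0)&(1,0)\\
2&-2-\zeta&1&(0,\ -2-\zeta)&(0,1)\\
3&1+2\zeta&\zeta&(1+2\zeta,\ 1+2\zeta)&(\zeta,\zeta)\\
4&-\zeta&1&(-\zeta,\ 1-\zeta)&(1,\zeta)
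\end{array}$$
In each row $\langle\delta_i,\gamma_i\rangle=1$. The classes $\iota_i(\delta_i)$ add up to zero. The classes $\iota_i(\gamma_i)$ form a $\ZZ$-basis of $\pi_1(\tA)=\Gamma^2$. Lemma \ref{curve} gives the third condition of Definition \ref{block}, with $\Theta=0$.
\end{proof}

Three curves cannot generate $\pi_1(\tA)$, so our second model requires one Luttinger surgery \cite{ADK}. Recall that this operation removes and reglues a small neighborhood of a Lagrangian torus. It does not change $e$, $\sigma$, or the symplectic form outside that neighborhood.

\begin{thm}\label{M3}
There is a block $M_3$ with three tori, $e(M_3)=1$ and $\sigma(M_3)=-1$.
\end{thm}

\begin{proof}
The imaginary part of a point of $\CC/\Gamma$ is well defined modulo $\sqrt3/2$. Let $\ell_1$ and $\ell_2$ be the circles in $\CC/\Gamma$ on which it equals $\sqrt3/6$ and $\sqrt3/3$. They are disjoint, they miss $0$, and each represents $1\in\Gamma$. Thus $L=\ell_1\times\ell_2$ is a Lagrangian torus in $\tA$ which misses $S\cup T_1\cup T_2\cup T_3$.

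Let $M_3$ be the result of $+1$ Luttinger surgery on $L$ along $\ell_1$. Mark $T_1,T_2,T_3$ as follows.
$$\begin{array}{c|cc|cc}
i&\delta_i&\gamma_i&\iota_i(\delta_i)&\iota_i(\gamma_i)\\ \hline
1&1&\zeta&(1,0)&(\zeta,0)\\
2&1&\zeta&(0,1)&(0,\zeta)\\
3&-1&1-\zeta&(-1,-1)&(1-\zeta,\ 1-\zeta)
\end{array}$$
Again $\langle\delta_i,\gamma_i\rangle=1$.

The product of two straight circles in the direction $\zeta$ meets $L$ once. Hence the meridian of $L$ is nullhomologous in $\tA-L$, and $H_1(\tA-L)=\Gamma^2$. The surgery kills the class of $\ell_1$, so
$$H_1(M_3)=\Gamma^2/\ZZ(1,0).$$
The $\delta_i$ add up to zero in this group, and the $\gamma_i$ generate it.

Near $L$, the surgery is the product of $\ell_2$ with a $\pm1$ Dehn surgery on the curve $\ell_1\subset \CC/\Gamma\times I$, relative to its surface framing. It is therefore equivalent to cutting along $\CC/\Gamma\times\ell_2$ and regluing by a Dehn twist about $\ell_1$ in the first factor. Consequently $M_3$ is a blow up of a torus bundle over a torus, and $\pi_1(M_3)$ is solvable. Its quotient by the normal closure of the $\gamma_i$ is solvable and perfect, hence trivial. This proves the second condition of Definition \ref{block}.

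Outside the surgery region the canonical class of $M_3$ agrees with $[S]$. Thus $K_{M_3}-[S]$ is a multiple $\Theta$ of the core torus of the surgery, which has square zero. Applying Lemma \ref{curve} with $j=3$ and with $U$ disjoint from the surgery region gives the third condition.
\end{proof}

\section{The main theorem}

We restate the essential case of Theorem A in terms of $c_1^2$ and $\chi_h$.

\begin{thm}\label{main}
For all integers $c,\chi$ with $2\le c\le 9\chi$ there is a closed minimal symplectic $4$-manifold $X_{c,\chi}$ with $b^+>1$,
$$c_1^2(X_{c,\chi})=c\quad\text{and}\quad\chi_h(X_{c,\chi})=\chi.$$
If $c\le 9\chi-1$, then $\pi_1(X_{c,\chi})\cong F_c$.
\end{thm}

\begin{proof}
Let $m=\lceil c/3\rceil$. Since $c\ge2$, we have $2m\le c\le 3m$. Take $3m-c$ copies of $M_3$ and $c-2m$ copies of $M_4$. These $m$ blocks contain
$$k=3(3m-c)+4(c-2m)=c+m$$
tori. Since $m\le3\chi$,
\begin{equation}\label{left}
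12\chi-k\ \ge\ 9\chi-c\ \ge\ 0 .
\end{equation}
We may therefore let $X=X_{c,\chi}$ be a fishtail replacement of $E(\chi)$ by these blocks. By Theorem \ref{glue} it is symplectic, with
$$e(X)=12\chi+m-k=12\chi-c,\qquad \sigma(X)=-8\chi-m+k=c-8\chi.$$
Thus $c_1^2(X)=c$ and $\chi_h(X)=\chi$.

The group $\pi_1(X)$ surjects onto $\pi_1(\mathcal G)\cong F_{k-m}=F_c$. Hence $b_1(X)\ge c$, and
$$b^+(X)=2\chi-1+b_1(X)\ge3.$$
Theorem \ref{minimal} shows that $X$ is minimal. If $c\le9\chi-1$, then $k<12\chi$ by \eqref{left}, and Proposition \ref{pi1} gives $\pi_1(X)\cong F_c$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Put $c=2e+3\sigma$ and $\chi=\frac14(e+\sigma)$. Then $e-3\sigma=4(9\chi-c)$, so the hypotheses say that $\chi$ is an integer and $0\le c\le9\chi$.

If $c\ge2$, take $X_{c,\chi}$. It is neither rational nor ruled because $b^+>1$. If $c\le1$ and $\chi\ge1$, then \cite[Theorem A]{ABBKP} provides a simply connected minimal symplectic 4-manifold with these invariants. Its fundamental group is free of rank zero, and it is not rational because minimal rational surfaces have $c_1^2\ge8$. The one remaining pair is $(c,\chi)=(0,0)$, for which we take $T^4$.
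\end{proof}

For example, replace $23$ of the $24$ fishtail fibers of the K3 surface using five copies of $M_4$ and one copy of $M_3$. The result $X_{17,2}$ is a minimal symplectic 4-manifold with $e=7$, $\sigma=1$ and free fundamental group. Similarly $X_{8,1}$, obtained from $E(1)$ using two copies of $M_4$ and one of $M_3$, has $e=4$ and $\sigma=0$.

\medskip

When two fishtail fibers are left over, the smooth structure can be varied.

\begin{prop}\label{botany}
If $2\le c\le 9\chi-2$, then $X_{c,\chi}$ can be chosen so that it is homeomorphic to infinitely many pairwise non-diffeomorphic minimal symplectic $4$-manifolds.
\end{prop}

\begin{proof}
By \eqref{left}, at least two fishtail fibers remain in $P$. We choose them so that $P$ contains a cusp neighborhood $V$, that is, the preimage of a disk containing two critical values whose vanishing cycles meet once. Write $X=X_{c,\chi}$, and let $F$ be a regular fiber in the interior of $V$.

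Let $X_g\supset V_g$ be obtained from $X\supset V$ by Fintushel--Stern knot surgery \cite{FS} on $F$ using the $(2,2g+1)$ torus knot, $g\ge1$. This knot is fibered, so $X_g$ is a symplectic sum of $X$ with the product of $S^1$ and the zero surgery on the knot. Both summands are minimal and neither is ruled, so $X_g$ is minimal \cite{Us}.

The vanishing cycles kill the $S^1$ factor and the meridian of the knot in $\pi_1(V_g)$. They therefore kill the longitude, which is identified with the meridian of $F$. Hence $V_g$, like $V$, is simply connected. Both have zero intersection form, with second homology $\ZZ$ carried isomorphically by the common boundary.

The same spin structures on $T^2$ extend over the knot exterior as over the solid torus which it replaces. So $V$ and $V_g$ induce the same spin structure on their boundary. By a theorem of Boyer \cite[0.7 and 0.8]{Bo}, a boundary identification of simply connected smooth spin 4-manifolds extends to a homeomorphism if it preserves the induced spin structures and is compatible with an isometry of the intersection forms. Thus $X_g$ is homeomorphic to $X$.

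The Seiberg--Witten series of $X$ is non-zero \cite{T1}, and $[F]$ has infinite order because $F$ is symplectic. The series of $X_g$ is obtained from that of $X$ by multiplying by the Alexander polynomial of the knot in the variable $\exp(2[F])$ \cite{FS,T3}. Hence $X_g$ has two basic classes which differ by $2r[F]$ for some $r\ge2g$. The largest divisibility of a non-zero difference of basic classes is a finite diffeomorphism invariant, and it tends to infinity with $g$.
\end{proof}

\section{Sums with other manifolds}

The only role of the leftover fishtail fiber in Proposition \ref{pi1} was to kill the fundamental group of the regular fiber. A symplectic sum can do this instead, and then all the fishtail fibers may be used.

\begin{proof}[Proof of Theorem B]
Let $F$ be a regular fiber in the interior of $P\subset X_{c,\chi}$. It is a symplectic torus of square zero, so after rescaling we can form the symplectic sum
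$$Y'=Y\#_{T,F}\,X_{c,\chi}.$$
The numbers $c_1^2$ and $\chi_h$ add under sums along tori. Usher's theorem \cite{Us} says in particular that a sum of minimal symplectic 4-manifolds along surfaces of positive genus is minimal. Hence $Y'$ is minimal.

Let $P'=P-nbd(F)$. By hypothesis, every loop on $\partial(nbd(F))$ is nullhomotopic in $Y'$. In particular this holds for every loop in a regular fiber of $P'$. As in the proof of Proposition \ref{pi1}, it follows that every loop in a component of $Z$ is nullhomotopic in $Y'$. The section meets $P'$ in a planar surface whose boundary curves lie in $\partial Z$ or in $\partial(nbd(F))$, so every loop in $P'$ is nullhomotopic as well.

The Seifert--Van Kampen theorem now identifies $\pi_1(Y')$ with the free product of $\pi_1(\mathcal G)\cong F_c$ and the quotient of $\pi_1(Y-T)$ by the loops on $\partial(nbd(T))$. Those loops, which include the meridian of $T$, are trivial. The second factor is therefore $\pi_1(Y)$.
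\end{proof}

Two problems remain. The first is the BMY inequality itself. By Theorem A, it is all that is needed to determine the Chern numbers of minimal symplectic 4-manifolds. The second is to decide which points with $8\chi_h<c_1^2\le9\chi_h$ are realized by simply connected manifolds. Our construction cannot do this by itself, because the fundamental group always surjects onto that of the gluing graph. We also do not know whether a symplectic 4-manifold with $c_1^2=9\chi_h$, other than $\CP^2$, can have free fundamental group.

\end{document}
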